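\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathbf{GL}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
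\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Db}{\mathrm{D}^b_{\mathrm{fg}}(\mathrm{Mod}_S^G)}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\pdim}{pdim}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Proj}{Proj}

\title[Symmetric modules and Hilbert schemes]{Stratifying derived categories of symmetric modules by Hilbert schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a semiorthogonal decomposition of the bounded derived category of equivariant modules over $\Sym(k^c\otimes k^\infty)$, for every $c$, in every characteristic, and for both the general linear group and the group of monomial matrices. The components come from Hilbert schemes of homogeneous ideals in $c$ variables. This extends a theorem of Ganapathy for $c=1$ and the general linear group, and answers his question about monomial matrices. We deduce that the regularity and projective dimension of these modules grow linearly up to a bounded error. The error need not stabilize: we disprove both Le--Nagel--Nguyen--R\"omer conjectures, and in characteristic zero our example is not even eventually quasi-linear.
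\end{abstract}
\maketitle

\section{Introduction}\label{s:intro}

Let $k$ be an infinite field, let $E$ be a vector space of dimension $c$, and put $A=\Sym(E)$. The ring $S(n)=A^{\otimes n}$ is the polynomial ring on a $c\times n$ matrix of variables, and $S=\bigcup_n S(n)$ is $\Sym(E\otimes k^\infty)$. Le, Nagel, Nguyen and R\"omer (LNNR) predicted that if $I\subset S$ is a homogeneous ideal stable under permuting the columns, then the regularity \cite{LNNRreg} and the projective dimension \cite{LNNRpd} of $I\cap S(n)$ are linear in $n$ for $n\gg0$.

Ganapathy \cite{Gan} proposed to explain such patterns by stratifying a derived category. His main theorem is a semiorthogonal decomposition for $\GL_\infty$-equivariant $S$-modules when $c=1$ and $k$ has characteristic $p>0$. He asked whether $\GL=\GL_\infty$ can be replaced by the much smaller group $\fM$ of monomial matrices \cite[\S5.2]{Gan}. For $c>1$ in positive characteristic, even the description of the $\GL$-prime ideals is recorded as open in \cite[\S1.3]{GanIII}. We treat all of these cases together.

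Let $G$ be $\GL$ or $\fM$, and let $\mathrm{Mod}_S^G$ be the category of $G$-equivariant $S$-modules that are polynomial representations of $G$. Fix $h\colon\bN\to\bN$ with $h(0)=1$. For $G=\fM$, let $Y_h$ be the projective scheme parametrizing graded quotient algebras of $A$ with Hilbert function $h$. For $G=\GL$, let $Y_h$ be its closed subscheme of Hopf algebra quotients, with $E$ primitive. Write $\cQ$ for the universal quotient. An \emph{induced module} on an integral closed subscheme $Y\subset Y_h$ is a sheaf of equivariant modules of the form
\begin{equation}\label{eq:ind}
\Ind(\cN)(n)=
\begin{cases}
\cQ^{\otimes n}\otimes\cN(k^n)&\text{if }G=\GL,\\[2pt]
\bigoplus_{T\subset[n],\,|T|=d}\ \cN(T)\otimes\cQ^{\otimes([n]\setminus T)}&\text{if }G=\fM.
\end{cases}
\end{equation}
In the first line, $\cN$ is a homogeneous strict polynomial functor with values in coherent sheaves on $Y$. In the second, it is a finitely generated $\mathfrak S_d$-equivariant $A^{\otimes d}\otimes\cO_Y$-module graded by $\mathbf Z_{>0}^d$, for some $d\ge0$. We prove the following theorem in Section~\ref{s:proofA}.

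\begin{mainthm}\label{thm:A}
For every $c$, in every characteristic, and for $G=\GL$ or $\fM$, there is a semiorthogonal decomposition
\[
\Db=\langle\,\cT_h\,\rangle_h,
\]
indexed by Hilbert functions in lexicographic order. Here $\cT_h$ is the triangulated subcategory generated by the complexes $\RG(Y,\Ind\cN)$ with $Y\subset Y_h$. Moreover, $\Hom(\cT_h,\cT_{h'})=0$ unless $h(j)\ge h'(j)$ for all $j$.
\end{mainthm}

For $c=1$ and $G=\GL$ in characteristic $p$, the quotients that occur are $k[x]/(x^{p^r})$ and $k[x]$, so Theorem~\ref{thm:A} is exactly \cite[Theorem~A]{Gan}. For $c=1$ and $G=\fM$, it answers Ganapathy's question affirmatively once his proposed components are closed under direct summands (Corollary~\ref{cor:question}). The proof also identifies the $\GL$-prime ideals of $S$ with the points of $\bigsqcup_hY_h$ (Proposition~\ref{prop:primes}).

\begin{remark}
For $G=\GL$ in characteristic zero, the $Y_h$ are Grassmannians and Theorem~\ref{thm:A} is due to Sam--Snowden \cite{SS}; the plan of pushing forward from a parameter space of quotients is theirs. Related results for smooth $\mathfrak S_\infty$-modules over $k[x_1,x_2,\ldots]/(x_i^{s+1})$ and for the divided power algebra are in \cite{NSY} and \cite{GanIII}. We do not use the shift theorems of \cite{GanII}, on which \cite{Gan} rests, but we do use shift functors. Induction by shifting goes back to \cite{CEFN,Nag}, and the form it takes in Proposition~\ref{prop:devissage} resembles Draisma's argument \cite{Dra}. The idea of obtaining vanishing from a split map to a shift comes from Djament \cite[Appendix~A]{Dja}.
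\end{remark}

\subsection{Asymptotics of Betti tables}
The components of a module $M$ in Theorem~\ref{thm:A} determine a closed set of quotients of $A$. This set controls the growth of the resolution of $M(n)$.

\begin{mainthm}\label{thm:B}
Let $M$ be a nonzero finitely generated $G$-equivariant $S$-module. There are integers $a\ge0$ and $0\le b\le c$ such that
\[
\reg M(n)=an+O(1),\qquad \pdim M(n)=bn+O(1).
\]
\end{mainthm}

Theorem~\ref{thm:Bprecise} identifies the slopes and treats every other direction in the Betti table. For ideals, the hypothesis with $G=\fM$ says that $I$ is symmetric and homogeneous in each column separately.

\subsection{LNNR conjectures}
Eventual linearity is known for symmetric monomial ideals with $c=1$ \cite{Mur,Rai}, and for $\GL$-equivariant modules if $k$ has characteristic zero \cite{SS,SSpd} or if $c=1$ \cite{Gan}. Further monomial cases are treated in \cite{LN}. The recent paper \cite{HKL} lists the general conjectures as open. They are false, and the error term in Theorem~\ref{thm:B} is needed for both groups. We write $[P]$ for $1$ if the statement $P$ holds and $0$ otherwise.

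\begin{mainthm}\label{thm:C}\leavevmode
\begin{enumerate}
\item For $c=11$ there is an $\fM$-stable ideal $I\subset S$ such that, for all $n\ge1$,
\[
\pdim S(n)/I(n)=11n-1+\epsilon(n),\qquad \reg S(n)/I(n)=n+\epsilon(n).
\]
Here $\epsilon(n)=[n\text{ is a perfect square}]$ in characteristic zero, and $\epsilon(n)=[p\mid n-1]$ in characteristic $p$.
\item In characteristic $p$ there is a homogeneous symmetric ideal $I\subset k[x_1,x_2,\ldots]$ such that $\pdim S(n)/(I\cap S(n))=n-1+[p\mid n]$ for all $n>2p$.
\item Let $k$ be algebraically closed of characteristic $p$, and let $m\ge2$ be prime to $p$. For $c=3$ there is a finitely generated $\GL$-equivariant module $M$ such that, for all $n\ge1$,
\[
\pdim M(n)=2n-1+[m\mid n+1],\qquad \reg M(n)=(p^2-1)n+[m\mid n+1].
\]
\end{enumerate}
\end{mainthm}

Part (2) refutes the projective dimension conjecture in the form with $c=1$ stated in \cite{Gan}. The mechanism behind (1) is already visible for quadrics.

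\begin{example}\label{ex:quadrics}
For $n\ge2$, let $I_n\subset k[x_1,\ldots,x_n,y_1,\ldots,y_n]$ be generated by all $y_iy_j$, all $x_iy_i$, and all $x_j(y_i-y_l)$ with $i,l\ne j$. The quotient ring is $k[x_1,\ldots,x_n]\oplus M$, where $M$ is generated by the $y_i$. Map $M$ to $\bigoplus_jk[x_j]u_j$ by $y_i\mapsto\sum_{j\ne i}u_j$. This map is bijective in degrees at least $2$, and in degree $1$ it has determinant $\pm(n-1)$. Taking local cohomology, we find that in characteristic $p$ the quotient ring has projective dimension $2n-1+[p\mid n-1]$ and regularity $1+[p\mid n-1]$.
\end{example}

\section{Preliminaries}\label{s:prelim}

\subsection{Equivariant modules}
For a finite set $T$, the ring $S(T)=A^{\otimes T}$ is graded by \emph{weights} $\alpha\in\bN^T$. We write $a(t)$ for $a\in A$ placed in slot $t\in T$, and $M(n)$ for $M([n])$, where $[n]=\{1,\ldots,n\}$. An \emph{FI-module over $S$} consists of $S(T)$-modules $M(T)$ with compatible maps for all injections of finite sets.

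\begin{defn}
An \emph{$\fM$-module} is an FI-module $M$ over $S$ with compatible $\bN^T$-gradings such that, for $T\subset T'$, the map $M(T)\to M(T')$ is an isomorphism onto the sum of the weight spaces supported in $T$. A \emph{$\GL$-module} is a module over $V\mapsto\Sym(E\otimes V)$ in the category of strict polynomial functors (of unbounded degree). It has an underlying $\fM$-module $M(T)=M(k^T)$.
\end{defn}

Taking $\bigcup_nM(n)$ identifies these with the equivariant modules of the introduction. We fix $G$ and say simply \emph{module}; an \emph{ideal} is a submodule of $S$. The category $\Db$ consists of the objects of the derived category with bounded, finitely generated cohomology.

Allowing the weight spaces to be quasi-coherent sheaves gives the notion of a module \emph{on} a noetherian $k$-scheme. Such a module is finitely generated if its weight spaces are coherent and it is generated in bounded total degree. Nagel and R\"omer \cite[Theorem~6.15]{NR} proved that finitely generated FI-modules over $R\otimes S$ are noetherian for any noetherian ring $R$. Hence all our finitely generated modules are noetherian. We compute $\RG(Y,-)$ by \v Cech complexes.

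\begin{lemma}\label{lem:serre}
Let $Y=\Proj R$ for a standard graded $k$-algebra $R$.
\begin{enumerate}
\item If $\cM$ is a finitely generated module on $Y$, then each $\rH^i(Y,\cM)$ is finitely generated.
\item Let $\widetilde M=\bigoplus_e\widetilde M_e$ be a finitely generated module on $\operatorname{Spec}R$, graded compatibly with $R$, and let $\cM$ be its sheaf. Then $\widetilde M_e\cong\RG(Y,\cM(e))$ for $e\gg0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Up to permutation there are finitely many weights of bounded total degree. So for large $e$ there is a surjection $\cO(-e)\otimes S\otimes W\to\cM$, where $W$ is the part of $\rH^0(Y,\cM(e))$ of total degree at most some bound. Its kernel is finitely generated, and descending induction on $i$ applies.

(2) We may replace $R$ by a polynomial ring. We must show that $\rH^i_{R_+}(\widetilde M)_e=0$ for $e\gg0$. This holds for $R(-e')\otimes F$ with $F$ a finitely generated module. Since $\widetilde M$ is a quotient of a finite sum of these, descending induction applies again.
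\end{proof}

\subsection{Shifts and annihilators}
Put $(\Sigma^sM)(T)=M(T\sqcup[s])$. Splitting by the weight in the new slots gives $\Sigma^s=\bigoplus_{\alpha\in\bN^s}\Sigma_\alpha$. The functors $\Sigma_\alpha$ are the iterated Hasse--Schur derivatives of \cite{GanII}. They are exact, and they preserve finite generation, as one checks on the modules $S\otimes W$. Note that $\Sigma_0$ is the identity.

A \emph{form} is an element $\delta\in A^{\otimes s}$ of a single weight $\alpha$. For $m\in M(T)$, let $\delta\cdot m\in M(T\sqcup[s])$ be the image of $m$ multiplied by $\delta$ in the new slots. This defines a natural map of modules
\[
\delta_M\colon M\to\Sigma_\alpha M.
\]
Up to reordering slots, $\delta'\cdot(\delta\cdot m)=(\delta\otimes\delta')\cdot m$. We say that $\delta$ \emph{kills} $M$ if $\delta_M=0$. The forms killing $M$ span an ideal $\Ann M$, and they kill all shifts and subquotients of $M$. If $\delta$ kills $M'\subset M$ and $\delta'$ kills $M/M'$, then $\delta\otimes\delta'$ kills $M$.

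A proper ideal $\fp$ is \emph{prime} if the forms outside $\fp$ are closed under $\otimes$. For $G=\GL$ this is the usual notion of a $\GL$-prime, since $\delta\otimes\delta'$ generates the product of the ideals generated by $\delta$ and $\delta'$. For $a_1,\ldots,a_r\in A_j$, we call the form
\[
\det(a_1,\ldots,a_r)=\det\bigl(a_i(t)\bigr)_{i,t\in[r]}\in A_j^{\otimes r}
\]
a \emph{determinant of degree $j$ and size $r$}.

\begin{lemma}\label{lem:cramer}
Let $C$ be an FI-module over $S$, and let $\delta_t=\det(b_{t,1},\ldots,b_{t,r_t})$ for $t\in[s]$. If elements $m_{\mathbf i}\in C(T)$ satisfy
$\sum_{\mathbf i}(b_{1,i_1}\otimes\cdots\otimes b_{s,i_s})\cdot m_{\mathbf i}=0$,
then $(\delta_1\otimes\cdots\otimes\delta_s)\cdot m_{\mathbf i}=0$ for every $\mathbf i$.
\end{lemma}
\begin{proof}
For $s=1$, the relation gives $\sum_ib_{1,i}(u)m_i=0$ in $C(T\sqcup[r_1])$ for each $u\in[r_1]$. Now multiply by the adjugate matrix. For larger $s$, apply this to the last slot, absorb the slots of $\delta_s$ into $T$, and use induction.
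\end{proof}

\subsection{Recollections on Hilbert schemes}
Haiman and Sturmfels \cite{HS} proved that the graded quotient algebras of $A$ that are locally free of rank $h(j)$ in each degree $j$ are represented by a projective scheme. For large $j_0$, it is a closed subscheme of the product over $1\le j\le j_0$ of the Grassmannians of rank $h(j)$ quotients of $A_j$. Let $\cI$ be the universal ideal. The Hopf locus is the zero scheme of the map $\cI\to\cQ\otimes\cQ$ induced by comultiplication. On this locus $T\mapsto\cQ^{\otimes T}$ is a $\GL$-module, because linear substitutions are built from scaling, comultiplication and multiplication.

Put $\cY=\bigsqcup_hY_h$. For a point $z\in\cY$, not necessarily closed, let $Q_z$ be the fibre of $\cQ$ and put
\[
\fp_z(T)=\ker(A^{\otimes T}\to Q_z^{\otimes T}),
\]
where the second tensor power is over the residue field. This is a prime ideal. If $z\in Y_h$, then $h(j)$ is the largest size of a determinant of degree $j$ outside $\fp_z$. For an ideal $\mathfrak a$, let $V(\mathfrak a)$ be the closed set $\{z:\mathfrak a\subset\fp_z\}$.

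Let $Y\subset Y_h$ be integral and closed, and let $\fp_Y$ be the prime attached to its generic point. It is the kernel of $A^{\otimes T}\to\rH^0(Y,\cQ^{\otimes T})$. Antisymmetrization makes the very ample bundle $\cL=\bigotimes_{j=1}^{j_0}\det\cQ_j$ a subbundle of $\cQ^{\otimes s}$, where $s=\sum_{j=1}^{j_0}h(j)$. It sends the Pl\"ucker--Segre coordinates to tensor products of determinants. So the homogeneous coordinate ring $R$ of $Y$ satisfies
\begin{equation}\label{eq:R}
R_e\subset A^{\otimes se}/\fp_Y,
\end{equation}
its homogeneous elements are classes of forms, and its multiplication is $\otimes$. In particular,
\begin{equation}\label{eq:VY}
V(\fp_Y)\cap Y_h=Y.
\end{equation}

\begin{defn}
A \emph{$\cQ$-module} on $Y$ is a finitely generated module $\cM$ on $Y$ for which $A\otimes\cM\to\Sigma^1\cM$ factors through $\cQ\otimes_{\cO_Y}\cM$. It is \emph{negligible} if it is killed by a form outside $\fp_Y$.
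\end{defn}

The class of $\cQ$-modules is closed under subquotients and the $\Sigma_\alpha$, and its members are killed by $\fp_Y$. A $\cQ$-module with zero generic fibre is negligible. Indeed, some nonzero $r\in R_e$ gives the zero map $\cM\to\cL^e\otimes\cM$, and $r_{\cM}$ factors through this map.

\subsection{Induced modules}
The \emph{level} of a weight $\alpha$ is $\sum_t\alpha_t$ if $G=\GL$, and the number of nonzero $\alpha_t$ if $G=\fM$. A module is \emph{pure of level $d$} if all its weights have level $d$. The data $\cN$ in \eqref{eq:ind} are the same as finitely generated pure modules on $Y$. The functor $\Ind$ is exact, and $\Ind\cN$ is a $\cQ$-module generated in the level of $\cN$. The same formula defines $\Ind_zN$ over the residue field of a point $z$.

Let $M^{<d}$ be the submodule generated by the weight spaces of level less than $d$. The weight spaces of level greater than $d$ form a submodule $M_{>d}$. Put $\tau_dM=M/(M^{<d}+M_{>d})$, which is pure of level $d$.

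\begin{lemma}\label{lem:ind}
Let $\cN$ be finitely generated and pure of level $d$, on $Y$ or at a point.
\begin{enumerate}
\item $\Sigma^s\Ind\cN$ is the direct sum of $\cQ^{\otimes s}\otimes\Ind\cN$ and of induced modules of lower level. A form $\delta$ acts by $m\mapsto\delta\otimes m$. In particular $\tau_d\Sigma^s\Ind\cN=\cQ^{\otimes s}\otimes\cN$.
\item If $L\subset\Ind\cN$ is a nonzero submodule, then $\Sigma^sL\to\tau_d\Sigma^s\Ind\cN$ is nonzero for some $s$.
\item If a $\cQ$-module $\cM$ is generated in level $d$, there is a natural surjection $\Ind(\tau_d\cM)\to\cM$ that is the identity in level $d$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For $\GL$, decompose $\cN(V\oplus k^s)$ by degree in $V$. For $\fM$, sort the summands in \eqref{eq:ind} by the intersection of $T$ with the new slots.

(2) Take $0\ne m\in L(n)$. For $\fM$, choose a summand $T$ in which $m$ has a nonzero component, and regard $[n]\setminus T$ as the new slots. The map in question sends $m$ to that component. For $\GL$, apply the diagonal $k^n\to k^n\oplus k^n$ to $m$. This gives an element of $(\Sigma^nL)(n)$ whose image in $\cQ^{\otimes n}\otimes\cN(k^n)$ is $m$ itself.

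(3) For $\fM$, use the maps $\cQ^{\otimes([n]\setminus T)}\otimes\cM(T)\to\cM(n)$. For $\GL$, we need $\cI(t)\cM(n)=0$ for $t\in[n]$. This follows from the relation $\cI\cdot m=0$ by applying the linear map $k^n\oplus k\to k^n$ that is the identity on $k^n$ and sends the new basis vector to the $t$-th one.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{s:proofA}

As in \cite{Gan,SS}, a \emph{semiorthogonal decomposition} is a totally ordered family of strictly full triangulated subcategories that generates the category and has no nonzero maps from an earlier member to a later one. Each object $X$ then has a unique finite filtration with pieces $F_hX\in\cT_h$. The projections $F_h$ are exact functors, and each $\cT_h$ is closed under direct summands.

The proof has three steps. We classify the prime ideals, we reduce $\cQ$-modules to induced modules, and we conclude by noetherian induction on the annihilator.

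\subsection{Prime ideals}

\begin{proposition}\label{prop:primes}
The map $z\mapsto\fp_z$ is a bijection from $\cY$ to the set of prime ideals.
\end{proposition}
\begin{proof}
The ideal $\fp_z$ determines $h$, and then determines the closure of $z$ by \eqref{eq:VY}. So the map is injective.

Let $\fp$ be prime, and write $\equiv$ for congruence modulo $\fp$. Let $h(j)$ be the largest size of a determinant of degree $j$ outside $\fp$. Call the determinants of this size \emph{maximal}, and fix one, $\delta_j=\det(b_{j,1},\ldots,b_{j,h(j)})$, outside $\fp$.

Two maximal determinants $\delta,\delta'$ of degree $j$ satisfy $\delta\otimes\delta'\equiv\delta'\otimes\delta$. Indeed, the difference is a $2\times2$ minor of the $h(j)$-th exterior power of a matrix $(a_i(t))$. For a generic matrix this minor vanishes on the locus of rank at most $h(j)$. It therefore lies in the ideal of minors of size $h(j)+1$, which is prime \cite{HE}, and those minors specialize into $\fp$.

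For a finitely supported sequence $\mathbf m=(m_j)$, let $\Lambda_{\mathbf m}$ be the span modulo $\fp$ of the tensor products of $m_j$ maximal determinants of degree $j$ for each $j$, arranged by increasing $j$. Tensoring and then sorting by degree makes $\bigoplus\Lambda_{\mathbf m}$ a ring. It is commutative by the previous paragraph, and products of nonzero homogeneous elements are nonzero because $\fp$ is prime. Let $K$ be its field of homogeneous fractions of multidegree zero.

For $a\in A_j$, let $\delta_{j,i}(a)$ be $\delta_j$ with $b_{j,i}$ replaced by $a$. Expanding $\det(a,b_{j,1},\ldots,b_{j,h(j)})\equiv0$ along the first slot gives
\begin{equation}\label{eq:laplace}
a\otimes\delta_j\equiv\sum_ib_{j,i}\otimes\delta_{j,i}(a).
\end{equation}
Let $Q=\bigoplus_{j,i}Kb_{j,i}$ and $\zeta_i(a)=\delta_{j,i}(a)/\delta_j\in K$. Define a $K$-linear projection $\pi\colon K\otimes A\to Q$ by $\pi(a)=\sum_i\zeta_i(a)b_{j,i}$, and write $\pi$ also for its tensor powers.

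Let $u$ be a form of weight $(j_1,\ldots,j_s)$ and put $\delta=\delta_{j_1}\cdots\delta_{j_s}$. Using \eqref{eq:laplace} in each slot, we get
\[
u\otimes\delta\equiv\sum_{\mathbf i}b_{\mathbf i}\otimes\lambda_{\mathbf i},
\qquad
\pi(u)=\sum_{\mathbf i}(\lambda_{\mathbf i}/\delta)\,b_{\mathbf i},
\]
where $b_{\mathbf i}=b_{j_1,i_1}\otimes\cdots\otimes b_{j_s,i_s}$ and the $\lambda_{\mathbf i}$ lie in the same $\Lambda_{\mathbf m}$ as $\delta$. By Lemma~\ref{lem:cramer} for $S/\fp$ and by primality, $u\in\fp$ if and only if all $\lambda_{\mathbf i}$ vanish. Thus $\fp(s)=A^{\otimes s}\cap\ker\pi$.

It remains to see that $\ker\pi\subset K\otimes A$ is an ideal, and a Hopf ideal if $G=\GL$. It is spanned by the elements $a-\sum_i\zeta_i(a)b_{j,i}$. Let $\nu$ be multiplication by an element of $E$ or, if $G=\GL$, the comultiplication $A\to A\otimes A$. Applying $\nu$ in one slot preserves $\fp$. Apply it to the first slot of \eqref{eq:laplace}, and then apply $\pi$. By multilinearity $\pi(\delta_{j,i}(a))=\zeta_i(a)\pi(\delta_j)$, and $\pi(\delta_j)\ne0$. Cancelling this factor gives $\pi\nu(a-\sum_i\zeta_i(a)b_{j,i})=0$, as required. So $Q$ is a $K$-point of $Y_h$, and $\fp=\fp_z$ for its image $z$.
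\end{proof}

\subsection{Reducing to induced modules}
Fix an integral closed subscheme $Y\subset Y_h$.

\begin{lemma}\label{lem:sheafify}
Let $M$ be a finitely generated module killed by $\fp_Y$. There is a $\cQ$-module $\cM$ on $Y$ with no higher cohomology, and a map $M\to\rH^0(Y,\cM)$ whose kernel and cokernel are killed by a form outside $\fp_Y$.
\end{lemma}
\begin{proof}
By \eqref{eq:R}, each $r\in R_e$ defines a map $r_M\colon M\to\Sigma^{se}M$. Let $\widetilde M_e$ be the sum of the images of these maps. The rule $r'(r\cdot m)=(rr')\cdot m$ is the action of the form $r'$ on $\Sigma^{se}M$. So it is well defined, and it makes $\bigoplus_e\widetilde M_e$ a graded quotient of $R\otimes M$.

The associated sheaf is a $\cQ$-module. To see this, write a local section of $\cI_j$ as $r^{-1}\sum a_i\otimes r_i$ with $a_i\in A_j$ and $r,r_i\in R_e$. Then $\sum a_i\otimes r_i$ vanishes in $\cQ_j\otimes\cL^e$, so it is zero modulo $\fp_Y$ and kills every shift of $M$.

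Let $\cM$ be the $e$-th twist of this sheaf, with $e$ so large that $\RG(Y,\cM)=\widetilde M_e$ (Lemma~\ref{lem:serre}). Choose $0\ne r\in R_e$. The kernel of $r_M\colon M\to\widetilde M_e$ is killed by $r$. So is the cokernel, because $r\cdot(r'\cdot m)=r'\cdot(r\cdot m)$ for all $r'\in R_e$ by the commutativity of $R$.
\end{proof}

\begin{proposition}\label{prop:devissage}
Let $\cC$ be a class of $\cQ$-modules on $Y$ closed under isomorphisms, extensions and kernels of surjections. Suppose that $\cC$ contains the negligible modules, and contains $\Ind\cN$ whenever $\cN$ is torsion-free over $\cO_Y$. Then $\cC$ contains every $\cQ$-module.
\end{proposition}
\begin{proof}
We show by induction on $d$ that $\cC$ contains all $\cM$ generated in levels at most $d$. Since $\cM^{<d}\in\cC$, we may assume that $\cM$ is generated in level exactly $d$. By noetherian induction we may also assume that all proper quotients of $\cM$ lie in $\cC$. Put $\cN=\tau_d\cM$.

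Suppose first that $\tau_d(\delta_\cM)\colon\cN\to\tau_d\Sigma_\alpha\cM$ fails to be injective for some form $\delta\notin\fp_Y$ of weight $\alpha$. Then the preimage $\cM'$ of $(\Sigma_\alpha\cM)^{<d}$ under $\delta_\cM$ is nonzero, so $\cM/\cM'\in\cC$. The map $\cM'\to(\Sigma_\alpha\cM)^{<d}$ has negligible kernel. Its target and its cokernel are generated in levels less than $d$, so they lie in $\cC$, and hence so does its image. Thus $\cM'\in\cC$ and $\cM\in\cC$.

Suppose instead that all these maps are injective. Let $M$, $N$ and $Q$ be the fibres at the generic point $\eta$. Choose elements of each $A_j$ that map to a basis of $Q_j$; their determinants lie outside $\fp_Y$. Lemma~\ref{lem:cramer}, applied to the FI-modules $[s]\mapsto(\tau_d\Sigma^sM)(T)$, shows that
\[
\tau_d\Sigma^s\Ind_\eta N=Q^{\otimes s}\otimes N\longrightarrow\tau_d\Sigma^sM
\]
is injective for every $s$. By Lemma~\ref{lem:ind}(2), the surjection $\Ind\cN\to\cM$ is therefore injective at $\eta$. Consequently $\cM$ surjects onto $\Ind(\cN/\cN_{\mathrm{tors}})$, and the kernel has zero generic fibre. That kernel is negligible, so $\cM\in\cC$.
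\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
For a closed set $Z\subset\cY$, let $\cT(Z)$ be the triangulated subcategory generated by the complexes $\RG(Y,\Ind\cN)$ with $Y\subset Z$ integral and closed. It lies in $\Db$ by Lemma~\ref{lem:serre}, and $\cT_h=\cT(Y_h)$.

\begin{proposition}\label{prop:generation}
Every finitely generated module $M$ lies in $\cT(V(\Ann M))$.
\end{proposition}
\begin{proof}
Suppose not, and choose a counterexample with $\fp=\Ann M$ maximal. Then $\cT=\cT(V(\fp))$ contains every finitely generated module whose annihilator strictly contains $\fp$.

Suppose that $\delta\otimes\delta'\in\fp$ with $\delta,\delta'\notin\fp$. The kernel of $\delta_M$ is killed by $\delta$ and its image is killed by $\delta'$, so $M\in\cT$, a contradiction. Thus $\fp$ is prime, and $\fp=\fp_Y$ for some $Y$ by Proposition~\ref{prop:primes}.

Consider the class of $\cQ$-modules $\cM$ on $Y$ with $\RG(Y,\cM)\in\cT$. It contains the induced modules because $Y\subset V(\fp)$. It contains the negligible modules, because their cohomology is finitely generated with annihilator strictly larger than $\fp$. By Proposition~\ref{prop:devissage} it contains all $\cQ$-modules. Lemma~\ref{lem:sheafify} now gives $M\in\cT$, again a contradiction.
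\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The $\cT_h$ generate by Proposition~\ref{prop:generation}. Suppose that $h(j)<h'(j)=r$ for some $j$, as happens when $h$ precedes $h'$. Let $M$ be a cohomology module of a generator of $\cT_h$. Every determinant of degree $j$ and size $r$ kills $M$. It suffices to show that there are no nonzero maps from $M$ to any translate of $\RG(Y,\Ind\cN)$ for $Y\subset Y_{h'}$.

Cover $Y$ by finitely many affine open sets, on each of which some such determinant is a nowhere vanishing section of $\cQ_j^{\otimes r}$. The \v Cech complex is built from modules $F=\rH^0(O,\Ind\cN)$, where $O$ is affine and carries such a determinant $\delta$. As $O$ is affine, $\delta\colon\cO_O\to\cQ_j^{\otimes r}|_O$ splits. So $\delta_F$ is a split injection by Lemma~\ref{lem:ind}(1). The exact functor $\Sigma_\alpha$ and the transformation $\delta\colon\mathrm{id}\to\Sigma_\alpha$ extend to the derived category. For any $\varphi\colon M\to F[i]$ we get
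\[
\delta_{F[i]}\circ\varphi=\Sigma_\alpha(\varphi)\circ\delta_M=0,
\]
and hence $\varphi=0$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:B} and Theorem~\ref{thm:C}}\label{s:proofBC}

\subsection{Asymptotics of Betti tables}
Restricting the group and extending the field preserve finite generation and Betti numbers. So in this subsection $G=\fM$ and $k$ is algebraically closed.

\begin{defn}
The \emph{support} of $X\in\Db$ is
\[
\supp X=\bigcup_h\ Y_h\cap V(\Ann\rH^*(F_hX)).
\]
\end{defn}

This closed set meets only finitely many $Y_h$. Applying Proposition~\ref{prop:generation} to the cohomology of $F_hX$, and then applying $F_h$ again, shows that $X\in\cT(\supp X)$.

Fix a linear function $\ell\colon\mathbf R^2\to\mathbf R$. Let $\ell_n(X)$ be the maximum of $\ell(i,j)$ over the pairs with $\Tor_i^{S(n)}(X(n),k)_j\ne0$. For a closed point $z$, define $\ell(Q_z)$ in the same way from $\Tor^A(Q_z,k)$. Theorem~\ref{thm:B} follows from the next result by taking $\ell=j-i$ and $\ell=i$.

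\begin{theorem}[Theorem~\ref{thm:B}, precise version]\label{thm:Bprecise}
For a nonzero finitely generated module $M$,
\[
\ell_n(M)=n\cdot\max_z\ell(Q_z)+O(1),
\]
where $z$ runs over the closed points of $\supp M$.
\end{theorem}

The difficulty is to rule out cancellation, both between strata and inside sheaf cohomology. We do so by isolating one point of the support. For a subspace $U\subset A_j$, let $\Delta_UX$ be the mapping cone of
\[
\mu_X\colon U\otimes X\to\Sigma_jX.
\]
Let $Z_U\subset\cY$ be the closed set where $U\to\cQ_j$ is not bijective. By Lemma~\ref{lem:ind}(1),
\begin{equation}\label{eq:Delta}
\Delta_U\Ind\cN=\Ind\bigl(U\otimes\cN\to\cQ_j\otimes\cN\bigr)\oplus(\text{induced modules of lower level}).
\end{equation}
The homology of the two-term complex is supported on $Y\cap Z_U$, so it is filtered by pure modules on integral subschemes of that set. Hence $\Delta_U$ preserves every $\cT(Z)$, and in particular $F_h\Delta_UX\cong\Delta_UF_hX$. Induction on the level gives
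\begin{equation}\label{eq:cut}
X\in\cT(Z)\quad\Longrightarrow\quad\Delta_U^mX\in\cT(Z\cap Z_U)\ \text{ for }m\gg0.
\end{equation}

\begin{lemma}\label{lem:nakayama}
If $z$ is a closed point of $Z_U\cap\supp X$, then $z\in\supp\Delta_UX$.
\end{lemma}
\begin{proof}
Say $z\in Y_h$. We may assume that $X\in\cT_h$. Call a module \emph{null} if it is killed by a form outside $\fp_z$. Null modules form a Serre subcategory stable under shifts. Some cohomology module $M$ of $X$ is not null, and it suffices to show that $\ker\mu_M$ or $\coker\mu_M$ is not null. Since $X\in\cT_h$, the module $M$ and its subquotients have the following property:
\begin{itemize}
\item[$(*)$] every determinant of degree $i$ and size greater than $h(i)$ has a tensor power that kills the module.
\end{itemize}

Suppose that $\dim U>h(j)$. If $\ker\mu_M$ were null, then so would be the kernel of each iterate $U^{\otimes m}\otimes M\to\Sigma_j^mM$. By $(*)$, applied to the determinant of a basis of $U$, one of these kernels contains a copy of $M$. This settles the first case.

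Otherwise $U\to(Q_z)_j$ is not surjective. Assume that $\coker\mu_M$ is null. This property passes to quotients of $M$, so by noetherianity we may assume that all proper quotients of $M$ are null. By the snake lemma, every nonzero submodule $M'$ is then non-null with $\coker\mu_{M'}$ null. Replace $M$ by a nonzero submodule whose annihilator $\fp$ is maximal. Every form outside $\fp$ now acts injectively on $M$, so $\fp$ is prime, say $\fp=\fp_Y$ with $Y\subset Y_{h'}$. As $M$ is not null, $\fp\subset\fp_z$, so $h'\ge h$ pointwise. Property $(*)$ gives $h'\le h$. Thus $z\in Y$ by \eqref{eq:VY}.

Let $\cC$ be the class of $\cQ$-modules $\cM$ on $Y$ such that no nonzero submodule of $M$ embeds in $\rH^0(Y,\cM)$. It contains the negligible modules and is closed under submodules and extensions. By Lemma~\ref{lem:sheafify} it does not contain every $\cQ$-module. So Proposition~\ref{prop:devissage} gives a nonzero $M'\subset M$ that embeds in $\rH^0(Y,\Ind\cN)$ with $\cN$ torsion-free, and hence in the stalk of $\Ind\cN$ at $z$. By Krull's intersection theorem, there is a largest $e$ such that $M'$ lies in $\fm_z^e$ times this stalk. Therefore $M'$ has a nonzero quotient
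\[
L\subset\Ind_z(\fm_z^e\cN/\fm_z^{e+1}\cN).
\]
By Lemma~\ref{lem:ind}(1), the module $L$ is not null and $(Q_z)_j\otimes L\to\Sigma_jL$ is injective. So $\coker\mu_L$ contains a copy of $L$. But it is a quotient of the null module $\coker\mu_{M'}$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:isolate}
Let $z$ be a closed point of $\supp M$, and let $B$ be the module $T\mapsto Q_z^{\otimes T}$. Some composite of functors $\Delta_U$ takes $M$ to a nonzero complex $X$ whose cohomology modules are finite iterated extensions of copies of $B$.
\end{lemma}
\begin{proof}
Write $Q_z=A/I$. If $z'\ne z$ is another closed point, with ideal $I'$, choose $j$ with $I_j\ne I'_j$. Some complement $U$ of $I'_j$ in $A_j$ is not a complement of $I_j$, and then $z\in Z_U$ and $z'\notin Z_U$. Since $\supp M$ is noetherian, finitely many such sets $Z_U$ cut it down to $\{z\}$. By \eqref{eq:cut} and Lemma~\ref{lem:nakayama}, some composite takes $M$ to a nonzero $X\in\cT(\{z\})$.

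Now choose a complement $U_j$ of $I_j$ for every $j$. By \eqref{eq:Delta}, each $\Delta_{U_j}$ lowers the level of the generators of $\cT(\{z\})$. So all sufficiently long composites of these functors send $X$ to zero. After applying a longest composite that does not, we may assume that $X\ne0$ and $\Delta_{U_j}X=0$ for all $j$.

Let $L\ne0$ be a cohomology module of $X$ and put $U=\bigoplus U_j$. Then $U\otimes L\cong\Sigma^1L$, so $L(T)\cong U^{\otimes T}\otimes L(\emptyset)$. For $a\in I$ and $v\in L(\emptyset)$, write $a\cdot v=\sum_uu\cdot\theta_{a,u}(v)$, where $u$ runs over a homogeneous basis of $U$. Since $X\in\cT(\{z\})$, some $I^{\otimes m}$ kills $L$. Hence every product of $m$ of the operators $\theta_{a,u}$ is zero, and they have a common nonzero null vector. This vector generates a copy of $B$ in $L$. The quotient $L/B$ again satisfies $U\otimes L/B\cong\Sigma^1(L/B)$ and is killed by $I^{\otimes m}$. We finish by induction on $\dim L(\emptyset)$.
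\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Bprecise}]
For the upper bound, it suffices to treat $X=\RG(Y,\Ind\cN)$ with $Y\subset\supp M$ and $\cN$ of level $d$. Let $\cP$ be the Koszul complex of $\cQ$ over $A$, and let $\cK$ be that of $\cN(d)$ over $S(d)$. Each has homology in only finitely many bidegrees. The Koszul complex of $X(n)$ is a sum of copies of $\RG(Y,\cK\otimes\cP^{\otimes(n-d)})$. On a small affine neighbourhood of a closed point $z$, the complex $\cP$ is homotopy equivalent to a complex of free modules whose ranks are the graded Betti numbers of $Q_z$. The \v Cech complex of a finite cover by such neighbourhoods gives $\ell_n(X)\le n\max_z\ell(Q_z)+O(1)$.

For the lower bound, start with the minimal multigraded free resolution of any complex $X(n+1)$, and take its part of weight $j$ in the last slot. This is a free resolution of $(\Sigma_jX)(n)$, and the degrees of its generators differ from the original ones by at most $j$. So $\ell_n(\Sigma_jX)\le\ell_{n+1}(X)+O(1)$. Since $\Sigma_0$ is the identity, also $\ell_n(\Delta_UX)\le\ell_{n+1}(X)+O(1)$. It therefore suffices to prove $\ell_n(X)\ge n\ell(Q_z)-O(1)$ for the complex $X$ of Lemma~\ref{lem:isolate}.

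Choose an internal degree $j$ in which $\ell(Q_z)$ is attained. Let $i_-\le i_+$ be the extreme values of $i$ with $\Tor_i^A(Q_z,k)_j\ne0$. By linearity, $\ell(Q_z)$ equals $\ell(i_-,j)$ or $\ell(i_+,j)$. Work in weight $(j,\ldots,j)$. By the K\"unneth formula, $\Tor_i(B(n),k)$ vanishes in this weight for $i$ outside $[ni_-,ni_+]$ and is nonzero at both ends. The long exact sequence gives the same statement for any nonzero iterated extension of copies of $B$. Let $t_-\le t_+$ be the extreme degrees in which $X$ has homology. In the hyper-Tor spectral sequence, the corners $(ni_-,t_-)$ and $(ni_+,t_+)$ survive. So $X(n)$ has nonzero Betti numbers at $(ni_\pm+t_\pm,nj)$, which gives the bound.
\end{proof}

\subsection{Le--Nagel--Nguyen--R\"omer conjectures}
We use the Auslander--Buchsbaum formula and the description of depth and regularity by local cohomology.

\begin{proof}[Proof of Theorem~\ref{thm:C}(1)]
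Let $W=k^2$, and let $C_1,C_2$ be endomorphisms of $W$ to be chosen later. Put $Q=k[y_1,y_2]/(y_1,y_2)^2$ and
\[
P=\bigl(Q/(y_2)\otimes W\bigr)\oplus\bigl(Q/(y_1)\otimes W\bigr),
\]
so that $P_0=W^2$ and $P_1=Q_1\otimes W$. Let $\psi\colon Q\otimes W\to P$ be the $Q$-linear map with $\psi(w)=(C_1w,C_2w)$. Then $\psi(y_\gamma\otimes w)=y_\gamma\otimes C_\gamma w$.

For a set $T$ of size $n$ and $t\in T$, consider the $Q^{\otimes T}$-modules
\[
F'_t=P_1\otimes Q^{\otimes(T\setminus t)}\ \subset\ F_t=P\otimes Q^{\otimes(T\setminus t)},
\]
with the first factor in slot $t$. Put $F'=\bigoplus_tF'_t$ and $F=\bigoplus_tF_t$. Let $\sigma\colon F'\to Q^{\otimes T}\otimes W$ be the sum of the inclusions given by $P_1=Q_1\otimes W$. Let $\psi_t\colon Q^{\otimes T}\otimes W\to F_t$ apply $\psi$ in slot $t$. Define a weight-preserving $Q^{\otimes T}$-linear map $\theta\colon F'\to F$ by
\[
\theta(v)_t=v_t-\psi_t\sigma(v).
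\]

Put $S'(T)=k[x,y_1,y_2]^{\otimes T}$ and $L=\bigoplus_tk[x_t]\otimes F_t$, where $x_u$ acts by zero on the $t$-th summand for $u\ne t$. Define an $S'(T)$-module
\[
M(T)=F'\oplus\bigoplus_tx_tk[x_t]\otimes F_t,
\]
in which the second summand is a submodule of $L$, the $y$'s act on $F'$ as before, and $x_tv=x_t\otimes\theta(v)_t$ for $v\in F'$. The part of $M(T)$ of weight zero in slot $t$ is $M(T\setminus t)$, so $M$ is an $\fM$-module. It is generated by the $8$-dimensional spaces $P_1\oplus x_tP_0$ of weight one in a single slot. The trivial square-zero extension $S'\oplus M$ is therefore $S/I$ for an $\fM$-stable ideal $I$, with $c=3+8$. Its local cohomology can be computed over $S'(n)$, and the summand $S'(n)$ has depth $3n$ and regularity $0$.

The map $M(n)\to L$ given by $\theta$ and the inclusion is $S'(n)$-linear. Its kernel is $\ker\theta$ and its cokernel is $\coker\theta$, both of finite length and in degrees at most $n$. The module $L$ is Cohen--Macaulay of dimension one, and $\rH^1_\fm(L)$ has top degree $n-1$. So $\rH^0_\fm(M(n))=\ker\theta$, and there is an exact sequence
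\[
0\to\coker\theta\to\rH^1_\fm(M(n))\to\rH^1_\fm(L)\to0.
\]
The socle of $F'$ over $Q^{\otimes n}$ is its part of total degree $n$, which is also the degree $n$ part of $F$. If $\theta$ is invertible in degree $n$, it follows that $M(n)$ has depth $1$ and regularity $n$. If not, $M(n)$ has depth $0$ and regularity $n+1$.

In degree $n$, the space $F$ is a sum of copies of $W^T$ indexed by the monomials $\prod_ty_{\gamma(t)}(t)$, for $\gamma\colon T\to\{1,2\}$. On such a copy, $\theta(w)_t=w_t-C_{\gamma(t)}\sum_uw_u$. If $\gamma$ has fibres of sizes $a$ and $b$, then $w\mapsto\sum_uw_u$ identifies the kernel on this copy with $\ker(1-aC_1-bC_2)$. So the formulas in the theorem hold with $\epsilon(n)=1$ exactly when $\det(1-aC_1-bC_2)=0$ for some $a,b\in\bN$ with $a+b=n$.

In characteristic $p$, take $C_1=C_2=1$. In characteristic zero, take
\[
C_1=\begin{pmatrix}-1&1\\-1&0\end{pmatrix},\qquad
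C_2=\begin{pmatrix}1&0\\0&0\end{pmatrix}.
\]
Then $\det(1-aC_1-bC_2)=(a+1)^2-n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(2)]
For a finite set $T$ of indices, put $x_T=\prod_{t\in T}x_t$. In this proof, $U$ always has size $2p$ and $B$ has size $p$. Let $J\subset S=k[x_1,x_2,\ldots]$ be generated by all $x_U$ and $x_B^2$. Let $\phi\colon S\to k$ be the linear map equal to $1$ on the monomials
\[
x_U\qquad\text{and}\qquad x_T^2x_l\quad(|T|=p-1,\ l\notin T),
\]
and to $0$ on all other monomials. It vanishes in degrees above $2p$. Put $\phi_j(f)=\phi(f|_{x_j=1})$. Let $I$ be spanned by the homogeneous $f\in J$ such that $\phi_j(gf)=0$ for all $j\ge1$ and all $g\in S$. This is a homogeneous symmetric ideal. Let $n>2p$ and put $R=S(n)/(I\cap S(n))$.

Take $U=[2p]$. No $x_n^ex_U$ lies in $I$, as $\phi_n$ is $1$ on it. For $l<n$ we have $x_lx_n^2x_U\in I$, since setting any one variable to $1$ leaves degree at least $2p+1$. So $(x_1,\ldots,x_{n-1})$ is an associated prime of $R$, and $R$ has depth at most one. We must show that $R$ has nonzero socle exactly when $p\mid n$.

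The ring $S(n)/(J\cap S(n))$ has no socle: a monomial outside $J$ stays outside $J$ when multiplied by a variable of largest exponent. Also $\phi_j(x_jf)=\phi_j(f)$, while for $f\in S(n)$ and $j>n$ we have $\phi_j(gf)=\phi(g|_{x_j=1}f)$. Since $J$ is generated in degree $2p$, it follows that a homogeneous $f\in S(n)$ represents a nonzero socle element of $R$ if and only if
\begin{equation}\label{eq:socle}
f\in J_{2p},\qquad\phi(f)\ne0,\qquad\phi_j(gf)=0\ \text{ for all }j\le n\text{ and }g\in S.
\end{equation}
We have $\phi_j(x_U)=[j\notin U]$ and $\phi_j(x_B^2)=\phi(x_B^2)=0$. So $\sum_{j\le n}\phi_j(f)=(n-2p)\phi(f)$ for $f\in J_{2p}\cap S(n)$, and \eqref{eq:socle} forces $p\mid n$.

For the converse, put $f_U=x_U-\sum_{B\subset U}x_B^2$. Let $g\ne1$ be a monomial not involving $x_j$. Then $\phi_j$ vanishes on every term of $gf_U$ unless $j\in U$ and $g$ is a variable $x_l$. In that case Lucas's theorem gives
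\[
\phi_j(x_lf_U)=
\begin{cases}
1-\binom{2p-1}{p-1}=0&\text{if }l\notin U,\\[2pt]
-\binom{2p-2}{p-1}=0&\text{if }l\in U.
\end{cases}
\]
Let $\mathbf 1_U\in k^n$ be the indicator vector of $U$. Then $f=\sum_{U\subset[n]}c_Uf_U$ satisfies \eqref{eq:socle} provided that $\sum c_U=1$ and $\sum c_U\mathbf 1_U=(1,\ldots,1)$. The affine span of the $\mathbf 1_U$ is the hyperplane of vectors with coordinate sum $2p=0$, since their differences include all differences of standard basis vectors. So suitable $c_U$ exist when $p\mid n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(3)]
Let $Y$ be an elliptic curve, $\cG$ a line bundle of order $m$, and $\cA$ a line bundle of degree $2$ with basis of sections $s,t$. Put $q=p^2$ and $\cE=\cA\oplus\cA$. The sections $(s,0)$, $(t,s)$, $(0,t)$ give a surjection $E\otimes\cO_Y\to\cE$ with kernel $\cA^{-2}$. The bundle $\cA^{q-2}\otimes\cG^{-1}$ has degree at least $4$, so it has two sections without common zeros. They make $\cN=\cA^2\otimes\cG$ a subbundle of $\cA^q\oplus\cA^q$, the span of the $q$-th powers in $\Sym^q\cE$.

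Put $\cQ=\Sym(\cE)/(\cN)$. Locally, this is the quotient of $A\otimes\cO_Y$ by a linear form and an additive form of degree $q$, which form a regular sequence in each fibre. So $\cQ$ is a flat family of Hopf quotients, and
\[
M(T)=\rH^0(Y,\cG\otimes\cQ^{\otimes T})
\]
is a finitely generated $\GL$-module by Lemma~\ref{lem:serre}. There is no $\rH^1$, because the degree $e$ part of the sheaf is a quotient of a sum of copies of $\cG\otimes\cA^e$.

The Koszul complex of $\cQ$ has homology
\[
\cO,\quad\cA^{-2},\quad\cN,\quad\cA^{-2}\otimes\cN=\cG
\qquad\text{in bidegrees}\qquad(0,0),\ (1,1),\ (1,q),\ (2,q+1).
\]
The internal degrees are distinct, so the complex is quasi-isomorphic to its homology. Hence $\Tor^{S(n)}(M(n),k)$ is the sum of the groups $\rH^*(Y,\cG\otimes\cL_1\otimes\cdots\otimes\cL_n)$, where each $\cL_i$ is one of these four bundles. Bidegrees add, and $\rH^1$ lowers the homological degree by one.

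Thus $\Tor_{2n}=\rH^0(\cG^{n+1})$, and $\Tor_{2n-1}$ contains $\rH^0(\cG^n\otimes\cN)\ne0$. This gives the projective dimension. Row $(q-1)n$ of the Betti table contains $\rH^0(\cG\otimes\cN^n)\ne0$. The only possible higher row is $(q-1)n+1$, which consists of the groups $\rH^1(\cG^{n+1-b}\otimes\cN^b)$ with $0\le b\le n$. Such a group is nonzero exactly when $b=0$ and $m\mid n+1$.
\end{proof}

\section{Postlude}\label{s:postlude}

\subsection{Monomial matrices and Murai's lines}
Let $c=1$ and $G=\fM$. Each nonempty $Y_h$ is a point, corresponding to $Q=k[x]/(x^{r+1})$ with $r\in\bN$ or to $Q=k[x]$. Write $\cT_r$ and $\cT_\infty$ for the components. Let $\cI_{m,r}$ be the symmetric ideal generated by $(x_1\cdots x_{m+1})^{r+1}$. The following is the decomposition asked for in \cite[\S5.2]{Gan}, with generation understood to include direct summands.

\begin{corollary}\label{cor:question}
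We have $\Db=\langle\cT_0,\cT_1,\ldots,\cT_\infty\rangle$. As a thick subcategory, $\cT_r$ is generated by the modules $W\otimes S/\cI_{m,r}$, and $\cT_\infty$ by the modules $W\otimes S$. Here $m\in\bN$ and $W$ is a polynomial representation of finite length.
\end{corollary}
\begin{proof}
Only the generators need checking. Put $\cI_{-1,r}=S$ and $B_m=\cI_{m-1,r}/\cI_{m,r}$. The modules $W\otimes B_m$ generate the same category as the $W\otimes S/\cI_{m,r}$, and
\[
B_m(n)=\bigoplus_{|T|=m}(x^{r+1}A)^{\otimes T}\otimes Q^{\otimes([n]\setminus T)}.
\]
We may assume that all weights of $W$ have the same level $d$, so that $W(n)=\bigoplus_{|T'|=d}W(T')$. Sorting by $|T\cap T'|$ writes $W\otimes B_m$ as a sum of induced modules. So it lies in $\cT_r$.

Conversely, let $N$ be pure of level $d$. By the syzygy theorem, $N(d)$ has a finite equivariant resolution by positively weighted modules that are free over $S(d)$. Filtering these by generation degree reduces us to $N(d)=W(d)\otimes S(d)$. If $Q=k[x]$, then $\Ind N=W\otimes S$. Otherwise $N(d)$ is filtered by the modules $W(d)\otimes B_m(d)$, and each of them induces to the summand of $W\otimes B_m$ on which $T\subset T'$.
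\end{proof}

Over $A$, the ring $k[x]/(x^{r+1})$ has Betti numbers only at $(0,0)$ and $(1,r+1)$. So by \eqref{eq:ind} and the K\"unneth formula, the Betti tables of any finitely generated $\fM$-module with $c=1$ lie on finitely many lines of integral slope, independent of $n$. This extends that part of Murai's theorem \cite{Mur} from ideals to modules.

\subsection{What remains of the conjectures}
Our results leave two questions open. The counterexamples to the regularity conjecture, and those in characteristic zero, all have $c>1$.

\begin{question}
For homogeneous symmetric ideals with $c=1$, is the regularity eventually linear? Is the projective dimension eventually linear in characteristic zero?
\end{question}

The proof of Theorem~\ref{thm:B} uses the grading by columns, which the ideals in Example~\ref{ex:quadrics} and Theorem~\ref{thm:C}(2) do not have.

\begin{question}
Does Theorem~\ref{thm:B} hold for every homogeneous symmetric ideal?
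\end{question}

\end{document}
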